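\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Higher rank actions with a rigid geometric structure]{Global
structure of higher rank actions and foliations with a rigid
geometric structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quiroga-Barranco obtained double coset models for certain isometric
actions with a dense orbit, and deduced the arithmeticity of totally
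geodesic Lie foliations with higher rank symmetric leaves. We
describe all smooth actions of higher rank semisimple groups and their
lattices on compact manifolds that preserve a rigid geometric
structure and a probability measure not singular with respect to
Lebesgue measure. No ergodicity, dense orbit or invariant smooth
volume is assumed. Every such action is the quotient, by a compact
group, of a fiber bundle of affine actions on compact homogeneous
spaces. This settles a conjecture of Gromov and Zimmer without any
transitivity hypothesis. In particular, it describes all isometric
actions of these groups on compact pseudoRiemannian manifolds.
\end{abstract}

\maketitle

\section{Introduction}
This work is concerned with a compact manifold $M$ on which a higher
rank semisimple Lie group, or one of its lattices, acts preserving a
geometric structure. The structures we have in mind are those called
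rigid by Gromov \cite{Gromov} (see Section~\ref{sec-prel}). They
include pseudoRiemannian metrics, affine connections, and conformal
structures in dimension at least $3$. To describe such actions is a
central problem in Zimmer's program \cite{Zimmer-ICM}. The problem
also bears on foliations with locally symmetric leaves, because such
leaves lift to the orbits of a semisimple group \cite{Zimmer-Lie}.

Throughout, $G$ is the group of real points of a simply connected
semisimple real algebraic group all of whose almost simple factors
have real rank at least $2$, and $\Delta$ is either $G$ or a lattice
in $G$. Actions are $C^\infty$ and need not be faithful, so every
connected linear semisimple Lie group with such factors is covered.

The basic examples are built as follows. Let $F$ be a compact manifold
on which a connected Lie group $H$ acts on the right, locally freely
and with open orbits. Thus $F$ is a finite union of spaces
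$\Lambda\backslash H$, with $\Lambda$ a cocompact lattice. A
diffeomorphism of $F$ is \emph{affine} if it preserves the Lie algebra
of vector fields defined by $H$. We call $F$ an \emph{affine
$\Delta$-space} if $\Delta$ acts on it by affine maps. For $\Delta=G$
we require that $F=\Lambda\backslash H$ and that $G$ act by right
translations through a homomorphism $G\to H$. If a compact subgroup
$K\subset H$ acts freely and commutes with $\Delta$, then $\Delta$
acts on the \emph{double coset} $F/K$, where it preserves a volume and
a connection.

Gromov and Zimmer conjectured that every action of $\Delta$ preserving
a volume and a rigid geometric structure is of such an algebraic
nature; see \cite{Fisher-survey,Fisher-ICM}. The conjecture has been
verified for connection preserving actions in low dimensions
\cite{Feres-affine,Goetze,Zeghib-affine}. Algebraic models are also
known under partial hyperbolicity assumptions \cite{DSVX}, and real
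analytic actions with an ergodic volume are studied in \cite{RHW}. For
pseudoRiemannian metrics one has the following result, which has no
restriction on the rank.

\begin{theorem}[Quiroga-Barranco \cite{Quiroga-Annals}]
\label{QB-thm}
Let a connected noncompact simple Lie group act isometrically, with a
dense orbit, on a compact connected pseudoRiemannian manifold $M$.
Suppose that the maximal lightlike subspaces tangent to $M$ have the
same dimension as those of a bi-invariant metric on the group. Then
the action lifts to a finite covering of $M$ which is equivariantly
diffeomorphic to a double coset.
\end{theorem}

This was used in \cite{Quiroga-Lie} to show that a totally geodesic
Lie foliation with a dense leaf and higher rank symmetric leaves is
arithmetic. Meigniez and Nozawa \cite{MN} have since removed the
totally geodesic hypothesis for Lie foliations and allowed most rank
one leaves.

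Without a dense orbit, double cosets can vary in nontrivial families.
For instance, $\operatorname{Sp}(2n,\Z)$ acts on the torus
$(\R^{2n}\otimes\R^2)/(\Z^{2n}\otimes\Z^2)$ and commutes with
$\operatorname{SL}(2,\Z)$. Both groups preserve the symmetric form
given by the product of the two symplectic forms. A representation of
a surface group in $\operatorname{SL}(2,\Z)$ with infinite image thus
yields a torus bundle over a surface with an isometric action of
$\operatorname{Sp}(2n,\Z)$. No finite covering of this bundle is a
product. Our goal is to prove that, up to a compact group, bundles of
this kind account for all actions.

\begin{mainthm}
Let $\Delta$ act on a compact connected manifold $M$ preserving a
rigid geometric structure of algebraic type. Suppose that $\Delta$
preserves a Borel probability measure which is not singular with
respect to Lebesgue measure. Then $M$ is the quotient of a bundle of
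affine $\Delta$-spaces by a compact group. More precisely, there
exist:
\begin{enumerate}
\item an affine $\Delta$-space $F$, for a Lie group $H$, on which
$\Delta$ is ergodic with respect to the Haar measure,
\item a fiber bundle $\widehat M\to B$ over a compact manifold, with
fiber $F$, whose transition maps are affine on the fibers and commute
with $\Delta$,
\item a compact Lie group $C$ acting freely on $\widehat M$, commuting
with $\Delta$ and carrying fibers to fibers by affine maps, and
\item a $\Delta$-equivariant diffeomorphism $\widehat M/C\to M$.
\end{enumerate}
For every $b\in B$, the identity component $K_b$ of the stabilizer
$C_b$ acts on the fiber over $b$ as a compact subgroup of $H$.
\end{mainthm}

Neither hypothesis can be dropped. The volume preserving actions of
Katok and Lewis \cite{KL} are not algebraic, and they preserve no
rigid structure \cite{BF}. The action of $\operatorname{SL}(n,\R)$ on
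the Hopf manifold $(\R^n\setminus\{0\})/2^{\Z}$ preserves a flat
connection but no probability measure. For a pseudoRiemannian metric
both hypotheses hold automatically. We thus obtain a higher rank
counterpart, in every signature, of the description of simple groups
of Lorentz isometries \cite{Gromov,AS,Zeghib-Lorentz}.

\begin{corollary}\label{cor-actions}
Under the hypotheses of the Main Theorem:
\begin{enumerate}
\item $\Delta$ preserves a smooth positive volume density.
\item $M$ is a disjoint union of compact invariant submanifolds, each
ergodic and finitely covered by a double coset $F/K_b$. If there is a
dense orbit, then $M$ is one of them.
\item For $\Delta=G$, every orbit closure and every ergodic invariant
probability measure is the image of a homogeneous one in a fiber
$\Lambda\backslash H$. The image of $\Lambda$ in the largest
centerless semisimple quotient of $H$ without compact factors is an
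arithmetic lattice.
\end{enumerate}
\end{corollary}

For foliations we can replace the transverse Lie structure of
\cite{Quiroga-Lie} by a transverse connection, and no dense leaf is
needed.

\begin{corollary}\label{cor-foliations}
Suppose that $G$ is almost simple, with maximal compact subgroup $K$.
Let $M$ be a compact connected Riemannian manifold with a totally
geodesic foliation whose leaves are isometrically covered by $G/K$.
Assume that the holonomy preserves a transverse affine connection and
a transverse Radon measure not singular with respect to Lebesgue
measure; this holds if the foliation is transversely pseudoRiemannian.
Then $M$ is finitely covered by $\widehat M/(C\times K)$, with
$\widehat M$ and $C$ as in the Main Theorem for $\Delta=G$, and the
leaves are the images of the $G$-orbits. If there is a dense leaf,
then $M$ is finitely covered by a double coset of $\Lambda\backslash
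H$.
\end{corollary}

The proof takes place in a bundle $P$ of higher order frames. As in
the work of Labourie, Mozes and Zimmer \cite{LMZ}, cocycle
superrigidity lifts invariant measures to $P$ once the action is
twisted by a homomorphism. We show that, near the lifted measures, a
rigid structure provides a parallelism on which the twisted action is
linear. This allows us to use Ratner's polynomial drift argument
\cite{Ratner-measure}, in the form given by Einsiedler
\cite{Einsiedler} for semisimple groups, although $P$ is neither
homogeneous nor complete. We obtain submanifolds of finite volume that
foliate an open subset of $P$. The main point is that this subset is
all of $P$: the volume of the leaves cannot blow up at finite
distance, and a bound on the volume prevents the leaves from
degenerating.

\section{Preliminaries on rigid structures and twisted actions}
\label{sec-prel}
We refer to \cite{Gromov,Feres-survey} for the basic facts on
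geometric structures. Let $n=\dim M$. For $j\geq1$, let $D^j$ be the
real algebraic group of $j$-jets at $0$ of diffeomorphisms of $\R^n$
fixing $0$. Let $L^j(M)$ be the principal $D^j$-bundle of $j$-jets at
$0$ of local parametrizations of $M$. A \emph{geometric structure of
algebraic type} and order $s$ is a smooth equivariant map from
$L^s(M)$ to a smooth real algebraic variety with an algebraic action
of $D^s$. For $j\geq s$, its derivatives up to order $j-s$ define a
map $\varphi^j:L^j(M)\to V^j$ to a smooth $D^j$-variety, with
$\varphi^j(qd)=d^{-1}\varphi^j(q)$. The projection $V^{j+1}\to V^j$ is
an affine bundle. The kernel of $D^{j+1}\to D^j$ is a vector group,
which acts on each fiber of this bundle by translations. The structure
is \emph{rigid} if, for some $j=k$, this action is free on the fibers
over the image of $\varphi^k$. In other words, an infinitesimal
automorphism of order $k+1$ is determined by its $k$-jet.

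From now on $M$ satisfies the hypotheses of the Main Theorem, and we
fix such a $k$. We write $D=D^k$, $D^+=D^{k+1}$, $P_M=L^k(M)$,
$\varphi=\varphi^k$, $\varphi^+=\varphi^{k+1}$ and $\fn=\ker(D^+\to
D)$. Let $V\subset V^k$ be the Zariski open set over which $\fn$ acts
freely, and let $V^+\subset V^{k+1}$ be its preimage.

Let $\fe_M$ be the $D^+$-module of $k$-jets at $0$ of vector fields on
$\R^n$. The jets that vanish at $0$ form the Lie algebra $\fd$ of $D$.
Vector fields on $M$ lift to $P_M$, and so every $(k+1)$-frame over
$q\in P_M$ defines an isomorphism $T_qP_M\cong\fe_M$. Suppose now that
$V_0\subset V$ is open and that $\lambda:V^+|_{V_0}\to\fn$ is a smooth
map such that
\begin{equation}\label{eq-lambda}
 \lambda(a\cdot y)=\lambda(y)+a\qquad\text{for all }a\in\fn.
\end{equation}
Every $q\in\varphi^{-1}(V_0)$ then has a unique lift $\sigma(q)\in
L^{k+1}(M)$ with $\lambda(\varphi^+(\sigma(q)))=0$. This gives a
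$\Delta$-invariant parallelism of $\varphi^{-1}(V_0)$ by $\fe_M$, in
which the elements of $\fd$ are the fundamental vector fields. We call
it a \emph{gauge} over $V_0$. By a partition of unity, there is a
gauge over all of $V$.

We next pass to an action of $G$, whose Lie algebra we denote by
$\fg$. If $\Delta=G$, we put $M^*=M$, $P=P_M$ and $\fe=\fe_M$. If
$\Delta$ is a lattice, we put
$$
 M^*=(G\times M)/\Delta,\qquad P=(G\times P_M)/\Delta,\qquad
 \fe=\fg\oplus\fe_M,
$$
where $\gamma(g,x)=(g\gamma^{-1},\gamma x)$, and we identify $P_M$
with the fiber of $P\to G/\Delta$ over the base point. A gauge,
together with the generators of the left $G$-action, then gives a
parallelism by $\fe$, which we also call a gauge. In both cases $P\to
M^*$ is a principal $D$-bundle over a connected manifold, and
$\varphi:P\to V$ is $G$-invariant. A $\Delta$-invariant probability
measure $\nu$ on $M$ induces a $G$-invariant one $\nu^*$ on $M^*$.

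Given a gauge, we regard each $w\in\fe$ as a vector field, called
\emph{constant}, and we write $q\exp w$ for its time one flow wherever
it is defined. The bracket of two constant fields at $q$ is denoted by
$\kappa_q(w,w')\in\fe$. We fix a Euclidean norm on $\fe$, so that each
gauge defines a Riemannian metric on its domain.

For a continuous, hence algebraic, homomorphism $\pi:G\to D$, the
\emph{twisted action} on $P$ is
$$
 g*q=g\,q\,\pi(g)^{-1}.
$$
It covers the action on $M^*$, and $\varphi(g*q)=\pi(g)\varphi(q)$.

\begin{lemma}\label{lem-gauge}
Let $v\in V$ be fixed by $\pi(G)$. There are a gauge over a
$\pi(G)$-invariant neighborhood of $v$ and a linear representation of
$G$ on $\fe$, equal to $\operatorname{Ad}\circ\pi$ on $\fd$, such that
\begin{equation}\label{eq-linear}
 g*(q\exp w)=(g*q)\exp(gw)
\end{equation}
whenever either side is defined.
\end{lemma}
\begin{proof}
By Levi's theorem $\pi$ lifts to $\pi^+:G\to D^+$, through which $G$
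acts on $V^+$, $\fn$ and $\fe_M$. By Sumihiro's theorem
\cite{Sumihiro}, $v$ has an invariant Zariski open neighborhood $W$ in
the complexification of $V$ that embeds equivariantly in a projective
space. Some homogeneous polynomial vanishes on $\overline W\setminus
W$ and not at $v$. It can be chosen invariant, since $G$ has no
characters and its modules are completely reducible. The set where it
does not vanish is an invariant affine neighborhood of $v$ in $W$.
Intersecting with the complex conjugate, we get one such neighborhood
$V_0$ defined over $\R$.

Over the affine variety $V_0$, the affine bundle $V^+$ is a vector
bundle, in which the trivial subbundle given by $\fn$ has a
complement. So there are real regular maps $\lambda$ satisfying
\eqref{eq-lambda}. They form an invariant affine subspace of a locally
finite $G$-module, and hence one of them is equivariant. For this one
we have $\sigma(q\pi(g)^{-1})=\sigma(q)\pi^+(g)^{-1}$. Therefore the
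twisted action of $g$ carries the constant field $w\in\fe_M$ to
$\pi^+(g)w$. In the lattice case it acts on the summand $\fg$ by
$\operatorname{Ad}(g)$.
\end{proof}

We call such a gauge \emph{$\pi$-linear}, and we denote by
$\fc\subset\fe$ the space of $G$-fixed vectors. By \eqref{eq-linear},
the local flows of $\fc$ commute with the twisted action.

Two standard facts will be used repeatedly. The first is the Borel
density theorem \cite{Zimmer-book}: an equivariant measurable map from
an ergodic probability $G$-space to a real algebraic $G$-variety is
almost everywhere equal to a fixed point. The second follows from
Whitehead's lemma: the $D$-conjugacy classes are open in the space of
homomorphisms $\fg\to\fd$, so there are countably many of them, and
nearby finite dimensional representations of $G$ are isomorphic.

Apart from the arithmeticity assertion in Corollary~\ref{cor-actions},
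the rank assumption enters only through the following form of Zimmer's
cocycle superrigidity theorem.

\begin{theorem}[{\cite[Theorems 1.3 and 1.4]{FM}}]\label{thm-super}
Let $\Delta$ act ergodically on a standard probability space $X$,
preserving the measure. Let $\alpha:\Delta\times X\to D$ be a Borel
cocycle that is bounded over compact subsets of $\Delta$. Then
$\alpha$ is cohomologous to a cocycle $\pi(g)c(g,x)$, where $\pi:G\to
D$ is a continuous homomorphism and $c$ takes values in a compact
group centralizing $\pi(G)$.
\end{theorem}

\begin{lemma}\label{lem-lift}
Let $\nu$ be an ergodic $\Delta$-invariant probability measure on $M$.
For some $\pi$ there is a probability measure on $P$, invariant and
ergodic for the twisted action, that projects to $\nu^*$.
\end{lemma}
\begin{proof}
Since $M$ is compact, Theorem~\ref{thm-super} gives a measurable
section $b$ of $P_M$ with $g\,b(x)=b(gx)\pi(g)c(g,x)$. The average of
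$b_*\nu$ over the compact group is invariant under the twisted action
of $\Delta$. In the lattice case, its product with the Haar measure of
$G$ descends to $P$ through the map $(g,q)\mapsto[g,q\pi(g)^{-1}]$. In
both cases we get a finite invariant measure over $\nu^*$, and we take
an ergodic component.
\end{proof}

\section{Homogeneous submanifolds associated to $M$}
\label{sec-homog}
In this section we identify the measures of Lemma~\ref{lem-lift}.
Invariance and ergodicity in $P$ refer to the action twisted by a
given $\pi$.

We fix finitely many unipotent one-parameter subgroups that generate
$G$, each projecting nontrivially to every simple factor. By Moore's
theorem \cite{Zimmer-book}, each of them is ergodic for every ergodic
invariant probability measure $m$. A point $q$ is \emph{generic} for
$m$ if
\begin{equation}\label{eq-generic}
 \frac1T\int_0^Tf(u_t*q)\,dt\longrightarrow\int f\,dm
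 \qquad(T\to\infty)
\end{equation}
for each of these subgroups $u$ and each $f\in C_c(P)$. Almost every
point is generic.

\begin{lemma}\label{lem-drift}
Let $v_j\to0$ be vectors in a finite dimensional $G$-module $\fr$,
none of them fixed by $G$. After passing to a subsequence, there are
one of the chosen subgroups $u$, times $T_j\to\infty$ and a nonzero
polynomial $p:\R\to\fr$ with $p(0)=0$, such that $u_{sT_j}v_j\to p(s)$
uniformly for $s\in[0,1]$.
\end{lemma}
\begin{proof}
We may assume that the same $u$ moves every $v_j$. The maps $t\mapsto
u_tv_j$ are nonconstant polynomials of bounded degree. Let $T_j$ be
the first positive time at which the norm is $1$. The rescaled
polynomials have supremum norm $1$ on $[0,1]$, so a subsequence
converges.
\end{proof}

\begin{propo}\label{prop-Ratner}
Let $m$ be an ergodic invariant probability measure on $P$. Its
support $S$ is a closed connected submanifold on which $\varphi$ is
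constant. In any gauge defined along $S$:
\begin{enumerate}
\item the tangent spaces of $S$ are all equal to one subspace
$\fh\subset\fe$,
\item $m$ is the normalized Riemannian volume of $S$, and
\item the constant fields in $\fh$ form a Lie algebra of vector fields
on $S$, which preserve $m$ and include the generators of the twisted
action.
\end{enumerate}
This Lie algebra does not depend on the gauge.
\end{propo}
\begin{proof}
By Borel density, $\varphi$ is constant on $S$ and its value is fixed
by $\pi(G)$. We first work in the domain $P_0\supset S$ of a
$\pi$-linear gauge. Let
$$
 \fh=\Big\{w\in\fe:\int wf\,dm=0
 \text{ for all }f\in C_c^\infty(P_0)\Big\}.
$$
This is a submodule, and the local flows of its elements preserve $m$
and $S$. The bracket $\kappa_q$ is an equivariant function of $q$, and
so is the linear map $\fg\to\fe$ that evaluates at $q$ the generators
of the twisted action. Hence both are constant on $S$. The generators
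preserve $m$, as do the brackets of fields in $\fh$. So along $S$ they
all coincide with elements of $\fh$. By the orbit theorem
\cite{Sussmann}, the orbits in $S$ of the local flows of $\fh$ are
connected immersed submanifolds with tangent space $\fh$. They are
$G$-invariant. Let $\fr$ be an invariant complement to $\fh$ in $\fe$.

We claim that one of these orbits has positive measure. Suppose not.
By Egorov's theorem there is a compact set $Y\subset S$ of positive
measure on which \eqref{eq-generic} holds uniformly, for each $f$ and
$u$. Since the flows of $\fh$ preserve $m$, the measure of
$(Y\exp w)\setminus Y$ tends to $0$ as $w\to0$ in $\fh$. Let
$\varepsilon>0$ be small, and let $Y'$ be the set of $x\in Y$ such
that $x\exp w\in Y$ for at least nine tenths of the $w$ in the
$\varepsilon$-ball of $\fh$. By Fubini's theorem $m(Y')>0$. Choose $x$
in $Y'$ and in the support of $m|_{Y'}$. There are points $y_j\in Y'$,
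outside the $\fh$-orbit of $x$, that converge to $x$. For $w$ in the
$\varepsilon$-ball of $\fh$ we can write
$$
 y_j\exp w=x\exp(\alpha_j(w))\exp(\beta_j(w)),\qquad
 \alpha_j(w)\in\fh,\quad\beta_j(w)\in\fr,
$$
where $(\alpha_j(w),\beta_j(w))\to(w,0)$ in the $C^1$ topology. For
large $j$ there is therefore a $w$ such that both $y_j\exp w$ and
$x_j=x\exp(\alpha_j(w))$ lie in $Y$. We have found
$$
 x_j\in Y,\qquad x_j\exp v_j\in Y,\qquad
 v_j\in\fr\setminus\{0\},\qquad v_j\to0 .
$$

Let $f\in C_c^\infty(P_0)$. Suppose first that, along a subsequence,
the $v_j$ are fixed by $G$. Comparing the time averages at $x_j$ and
$x_j\exp v_j$ by \eqref{eq-linear} gives $\int f(q\exp v_j)\,dm=\int
f\,dm$ for large $j$. Any limit of $v_j/|v_j|$ then lies in
$\fh\cap\fr$, which is impossible.

Otherwise we apply Lemma~\ref{lem-drift}. For small $a>0$, by
\eqref{eq-linear},
$$
 \frac1{T_j}\int_0^{aT_j}f\big(u_t*(x_j\exp v_j)\big)\,dt
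 =\int_0^af\big((u_{sT_j}*x_j)\exp(u_{sT_j}v_j)\big)\,ds .
$$
By the uniform convergence on $Y$, the left side tends to $a\int
f\,dm$, and the pairs $(s,u_{sT_j}*x_j)$ become equidistributed for
$ds\otimes m$. So the right side tends to $\int_0^a\int f(q\exp
p(s))\,dm\,ds$. It follows that $\int f(q\exp p(s))\,dm=\int f\,dm$
for all small $s\geq0$. Then the lowest nonzero coefficient of $p$
lies in $\fh\cap\fr$, which is again impossible. This proves the
claim.

By ergodicity, an $\fh$-orbit $O$ has full measure. On $O$ the measure
$m$ is invariant under the local flows of a frame of vector fields, so
it has a smooth positive density. The Riemannian volume of $O$ is
$G$-invariant, because $G$ acts on $\fh$ with determinant one. Hence
the density is constant, and $O$ has finite volume. Near any $q\in S$,
consider the chart
\begin{equation}\label{eq-plaques}
 (v,w)\longmapsto q\exp(v)\exp(w),\qquad v\in\fr,\quad w\in\fh,
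\end{equation}
and call \emph{plaques} the sets where $v$ is constant. A plaque that
meets $O$ is contained in $O$, and the volumes of the plaques are
bounded below. So $O$ meets finitely many plaques. Thus $O$ is a
closed submanifold and $O=S$.

Finally, $\varphi^+\circ\sigma$ is equivariant, and so it is constant
on $S$. By \eqref{eq-lambda}, the lift that defines any other gauge
differs from $\sigma$ by an element of $\fn$ determined by
$\varphi^+\circ\sigma$. Hence two gauges differ along $S$ by a
constant linear map of $\fe$.
\end{proof}

We call $S$ a \emph{$\pi$-homogeneous submanifold}, and we write $m_S$
and $\fh(S)$ for its measure and its tangent space. For $d\in D$, the
translate $Sd$ is homogeneous for $d^{-1}\pi d$. There is a second way
to move $S$.

\begin{lemma}\label{lem-translate}
Let $S$ be $\pi$-homogeneous and work in a $\pi$-linear gauge. Let
$v\in\fc$ be such that $\exp v$ is defined at some point of $S$. Then
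$\exp v$ maps an open conull subset of $S$ diffeomorphically onto an
open conull subset of a $\pi$-homogeneous submanifold $S_v$. It
carries $m_S$ to $m_{S_v}$, and generic points to generic points.
\end{lemma}
\begin{proof}
The domain of $\exp v$ is open and invariant, and it meets the support
of $m_S$. So it is conull. The image of $m_S$ is an ergodic invariant
probability measure, and we let $S_v$ be its support. The image of $S$
is a submanifold of full measure in $S_v$, so it has the same
dimension and is open. The last claim holds because $\exp v$ is
equivariant and continuous on a conull open set.
\end{proof}

The next result is an analogue of Ratner's countability theorem
\cite{Ratner-measure}.

\begin{lemma}\label{lem-countable}
For each $\pi$ there are countably many $\pi$-homogeneous submanifolds
$S^i$, each with a $\pi$-linear gauge, such that every
$\pi$-homogeneous submanifold is of the form $S^i_v$.
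\end{lemma}
\begin{proof}
Countably many $\pi$-linear gauges cover the fixed points of $\pi(G)$
in $V$. So it is enough to treat the homogeneous submanifolds in the
domain of one gauge, with a given dimension and with volume below a
given bound. Such an $S$ is determined by any pair $(x,\fh(S))$ with
$x\in S$, and these pairs lie in a second countable space. It
therefore suffices to prove the following: if $x_j\in S_j$ and
$(x_j,\fh(S_j))\to(x,\fh(S))$, then for large $j$ we have
$S_j=S_{v_j}$ for some $v_j\in\fc$.

Moving $x$ and $x_j$ along flows of $\fh(S)$ and $\fh(S_j)$, we may
assume that $x$ is generic for $m_S$. Let $\fr$ be an invariant
complement to $\fh(S)$. The charts \eqref{eq-plaques} at $x$, with
$\fh(S_j)$ in place of $\fh$, have uniform size. They show that $S_j$
contains a point $y_j=x\exp v_j$ with $v_j\in\fr$ and $v_j\to0$.

Suppose that infinitely many $v_j$ are not fixed by $G$, and apply
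Lemma~\ref{lem-drift}. Let $s>0$ be small. Since $x$ is generic and
lies in the support of $m_S$, there are times $t_j$ with $t_j/T_j\to
s$ and $u_{t_j}*x\to x$. Then the points
$$
 u_{t_j}*y_j=(u_{t_j}*x)\exp(u_{t_j}v_j)\in S_j
$$
converge to $x\exp p(s)$. The polynomial $p$ takes infinitely many
values near $0$. So the number of plaques contained in $S_j$ tends to
infinity, which contradicts the bound on the volume.

Hence $v_j\in\fc$ for large $j$, and $y_j$ is generic for $S_{v_j}$.
The closure of its orbit lies in $S_j$, so $S_{v_j}\subset S_j$. Both
are closed, connected and of the same dimension, and so they are
equal.
\end{proof}

We say that $S$ is \emph{full} if, in a $\pi$-linear gauge,
$$
 \fh(S)+\fc+\fd=\fe .
$$
This means that $G$ acts trivially on the quotient of $\fe/\fd$ by the
image of $\fh(S)$. The identification of $\fe/\fd$ with a tangent
space of $M^*$ depends only on the underlying linear frame. So
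fullness does not depend on the gauge, and it passes from $S$ to $Sd$.
The hypothesis on the invariant measure is used only in the next
result.

\begin{propo}\label{prop-full}
For some $\pi$ there is a full $\pi$-homogeneous submanifold.
\end{propo}
\begin{proof}
The absolutely continuous part of the given measure is invariant and
nonzero; let $\nu$ be its normalization. By Lemma~\ref{lem-lift},
every ergodic component of $\nu^*$ is the projection of some $m_S$.
Translating by $D$, we may take $\pi$ from a countable list. By
Lemma~\ref{lem-countable}, $\nu^*$ is then carried by the images in
$M^*$ of countably many smooth maps
$$
 (z,v)\longmapsto\operatorname{pr}(z\exp v),
$$
each defined on an open subset of some $S^i\times\fc$. One of these
images has positive Lebesgue measure. By Sard's theorem the
corresponding map has a regular point $(z,v)$.

At this point the derivative of $z\exp v$ with respect to $z$ has
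image $\fh(S^i_v)$. Its derivative in a direction $v'\in\fc$ is a
vector in $\fe$ that depends continuously and equivariantly on $z$. By
Borel density this vector lies in $\fc$. Hence
$\fh(S^i_v)+\fc+\fd=\fe$.
\end{proof}

\section{A foliation associated to $M$}
\label{sec-foliation}
Let $\Omega\subset P$ be the union of the full homogeneous
submanifolds, for all homomorphisms $\pi$. It is $D$-invariant, and it
is nonempty by Proposition~\ref{prop-full}. We now prove that
$\Omega=P$. We fix a \emph{reference gauge} defined on all of $P$, and
$\vol$ denotes the volume for its Riemannian metric.

\begin{lemma}\label{lem-open}
The set $\Omega$ is open. For $q\in\Omega$ there is a unique pair
$(\pi_q,S_q)$ such that $S_q$ is a full $\pi_q$-homogeneous
submanifold containing $q$. The homomorphism $\pi_q$, the space
$T_qS_q$ and the number $\vol(S_q)$ depend smoothly on $q$.
\end{lemma}
\begin{proof}
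Let $S\ni q$ be full and $\pi$-homogeneous. In a $\pi$-linear gauge,
define
\begin{equation}\label{eq-Theta}
 \Theta(w,v,a)=q\exp(w)\exp(v)\exp(a),\qquad
 (w,v,a)\in\fh(S)\times\fc\times\fd,
\end{equation}
on a small neighborhood of $0$. By fullness, $\Theta$ is a submersion.
The point $\Theta(w,v,a)$ lies in the homogeneous submanifold $S_v\exp
a$. The homomorphism and the tangent space of this submanifold depend
smoothly on $(w,v,a)$. In particular it is full for small parameters,
and so $\Omega$ is open. Its volume is also smooth in the parameters,
since it is $\vol(S)$ times the Jacobian of $\exp(v)\exp(a)$ along
$S$. For almost every $w$ and all $(v,a)$, the point $\Theta(w,v,a)$
is generic for $S_v\exp a$.

Next, a point $z$ can be generic for only one pair formed by a
homomorphism and a homogeneous submanifold. Indeed, let it be generic
for two pairs, with homomorphisms $\pi_1$ and $\pi_2$. For each of the
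chosen subgroups $u$, both points $u_tz\pi_1(u_t)^{-1}$ and
$u_tz\pi_2(u_t)^{-1}$ lie in a fixed compact set for an unbounded set
of times $t$. Since $D$ acts properly, the polynomial
$\pi_1(u_t)\pi_2(u_t)^{-1}$ is bounded on this set, and so it is the
identity. Hence $\pi_1=\pi_2$, and the two measures agree by
\eqref{eq-generic}.

Now let $\Theta'$ be defined in the same way from a second full
submanifold $S'\ni q$, possibly equal to $S$. The fiber product of
$\Theta$ and $\Theta'$ is a manifold, and its two projections are
submersions. By the previous paragraph, the homomorphisms and tangent
spaces given by $\Theta$ and by $\Theta'$ agree at almost every point
of the fiber product. By continuity they agree everywhere. At the
origin this shows that $S$ and $S'$ have the same homomorphism and the
same tangent space at $q$, so $S=S'$ by Proposition~\ref{prop-Ratner}.
This proves uniqueness. The three functions of $q$ are smooth because
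their compositions with the submersion $\Theta$ are smooth.
\end{proof}

The following estimate involves only the reference gauge, and so it
remains uniform as one approaches the boundary of $\Omega$.

\begin{lemma}\label{lem-variation}
Let $\ell(q)=\log\vol(S_q)$. In the reference gauge, for all
$q\in\Omega$ and $w\in\fe$,
$$
 |d\ell_q(w)|\leq(\dim\fe)\,\|\kappa_q\|\,|w| .
$$
\end{lemma}
\begin{proof}
Put $S=S_q$ and $\fh=\fh(S)$, and let $\Pi:\fe\to\fh$ be the
orthogonal projection. We show that
\begin{equation}\label{eq-variation}
 d\ell_q(w)=-\operatorname{tr}\big(\Pi\circ\kappa_q(w,\cdot)|_{\fh}\big).
\end{equation}
Both sides are linear in $w$. By fullness, we may assume that $w=W(q)$,
where $W$ is a field that is constant in a $\pi_q$-linear gauge and
belongs to $\fh(S)$, $\fc$ or $\fd$. In each case the flow $\Phi_t$ of
$W$ carries a neighborhood of $q$ in $S$ into $S_{\Phi_t(q)}$, for
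small $t$, and it preserves the normalized volumes. Hence
$\ell(\Phi_t(q))-\ell(q)$ is the logarithm of the Jacobian of $\Phi_t$
along $S$ at $q$. Its derivative at $t=0$ is minus the trace of the
map $w'\mapsto\Pi([W,w'](q))$, where $w'\in\fh$ is constant in the
reference gauge. By Proposition~\ref{prop-Ratner}, the components of
$W$ in the reference gauge are constant along $S$, and $w'$ is tangent
to $S$. So $[W,w'](q)=\kappa_q(w,w')$, which gives
\eqref{eq-variation}.
\end{proof}

We next show that submanifolds of bounded volume cannot degenerate. We
view $D$ as a group of matrices. For a nonzero nilpotent $N\in\fd$,
the element $\exp(tN)$ leaves every compact set as $t\to\infty$.

\begin{lemma}\label{lem-closed}
If $q_j\in\Omega$ converges to $q\in P$ and $\vol(S_{q_j})$ is
bounded, then $q\in\Omega$.
\end{lemma}
\begin{proof}
Write $S_j=S_{q_j}$, $\pi_j=\pi_{q_j}$ and $\fh_j=\fh(S_j)$, in the
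reference gauge. Passing to a subsequence, we may assume that $\fh_j$
converges to a subspace $\fh$.

We claim that $\fh\cap\fd$ contains no nonzero nilpotent element $N$.
Otherwise, choose $w_j\in\fh_j$ with $w_j\to N$. There are $\delta>0$
and a compact neighborhood $E$ of $q$ such that $S_j\cap E$ has volume
at least $\delta$ for large $j$. Given $r\geq1$, choose times
$t_1,\dots,t_r$ such that the right translates $E\exp(t_iN)$ are
pairwise disjoint. The flow of $N$ is complete. So for large $j$ the
maps $\exp(t_iw_j)$ are defined on $E$ and are uniformly close to
$\exp(t_iN)$. They preserve $S_j$ and its volume. The $r$ images of
$S_j\cap E$ are disjoint, and hence $\vol(S_j)\geq r\delta$. For large
$r$ this is a contradiction, which proves the claim.

For $X\in\fg$, let $X^P$ be the generator of the untwisted action on
$P$. The generator of the twisted action is tangent to $S_j$, that is,
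$$
 X^P(q_j)-d\pi_j(X)\in\fh_j .
$$
The first term converges. If $X$ is nilpotent and $d\pi_j(X)$ is
unbounded, then a limit of $d\pi_j(X)/|d\pi_j(X)|$ is a nonzero
nilpotent element of $\fh\cap\fd$. This contradicts the claim. Since
nilpotent elements span $\fg$, we may assume that $\pi_j$ converges to
a homomorphism $\pi$. By Whitehead's lemma, $d_j^{-1}\pi_jd_j=\pi$ for
some $d_j\to1$ in $D$. Replacing $q_j$ by $q_jd_j$, which does not
change the limit of the tangent spaces, we may assume that
$\pi_j=\pi$.

Each $\varphi(q_j)$ is fixed by $\pi(G)$, and hence so is
$\varphi(q)$. We pass to a $\pi$-linear gauge around $\varphi(q)$. Its
domain contains $S_j$ for large $j$. In this gauge $\fh_j$ and $\fh$
are submodules of $\fe$, and they are isomorphic for large $j$. The
space $\fh\cap\fd$ is unchanged. Let a prime denote the sum of the
nontrivial irreducible submodules of a module. As $G$ has no compact
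factors, every nontrivial irreducible submodule of $\fd$ contains a
vector of nonzero weight for a split torus, and such a vector is
nilpotent. So the claim shows that $\fh'$ injects into $(\fe/\fd)'$.
On the other hand, $S_j$ is full, and so
$$
 \dim\fh'=\dim\fh_j'\geq\dim(\fe/\fd)' .
$$
Therefore $\fh+\fc+\fd=\fe$.

Let $\Theta_j$ be the map \eqref{eq-Theta} for $q_j$ and $S_j$. These
maps converge in the $C^1$ topology, on a fixed neighborhood of $0$,
to the map given by the same formula for $q$ and $\fh$. The latter is
a submersion at $0$. Hence $q=\Theta_j(w_j,v_j,a_j)$ for large $j$,
with parameters tending to $0$. The tangent space of $(S_j)_{v_j}$
tends to $\fh$, so this submanifold is full for large $j$. Its
translate by $\exp a_j$ contains $q$.
\end{proof}

\begin{propo}\label{prop-all}
We have $\Omega=P$. Thus the submanifolds $S_q$ are the leaves of a
smooth $D$-invariant foliation of $P$.
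\end{propo}
\begin{proof}
Let $\gamma:[0,1]\to P$ be a smooth path with $\gamma([0,1))\subset
\Omega$. By Lemma~\ref{lem-variation}, $\ell$ is bounded along
$\gamma([0,1))$. By Lemma~\ref{lem-closed}, $\gamma(1)\in\Omega$.
Since $\Omega$ is open, it is a union of components of $P$. It is
nonempty and $D$-invariant, and $M^*$ is connected, so $\Omega=P$.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec-proof}
By uniqueness in Lemma~\ref{lem-open}, $\pi_{qd}=d^{-1}\pi_qd$. The
conjugacy class of $\pi_q$ is locally constant, and so it is constant.
Fix $\pi$ in this class, and let $Z$ be the centralizer of $\pi(G)$ in
$D$. Then
$$
 Q=\{q\in P_M:\pi_q=\pi\}
$$
is a principal $Z$-bundle over $M$. The twisted action of $\Delta$
preserves $Q$, commutes with $Z$ and covers the given action on $M$.

For $q\in Q$, put $F_q=S_q\cap P_M$. If $\Delta=G$, then $F_q=S_q$. If
$\Delta$ is a lattice, then $S_q\to G/\Delta$ is equivariant, so
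$S_q=(G\times F_q)/\Delta$. In both cases $F_q$ is a closed
submanifold of $Q$ on which $\Delta$ is ergodic. It has finite volume,
which depends continuously on $q$. Its tangent bundle is trivialized
by the Lie algebra of constant fields $\fh_q=\fh(S_q)\cap\fe_M$, which
$\Delta$ preserves. We write $m_q$ for its normalized volume. For
$z\in Z$ we have $F_{qz}=F_qz$, and $z$ carries $m_q$ to $m_{qz}$.

We first show that each $F_q$ is compact. Since $M$ is compact, there
is a compact set $E\subset Q$ with $EZ=Q$. By continuity of the
tangent spaces and of the volumes, there are a compact set $E'\subset
Q$ and $\delta>0$ such that $m_e(E')\geq\delta$ for all $e\in E$.
Hence $m_{ez}(E'z)\geq\delta$ for all $z\in Z$. If $F_q$ were not
compact, it would contain points $e_iz_i$ with $z_i\to\infty$.
Infinitely many of the sets $E'z_i$ would then be pairwise disjoint,
and each would have $m_q$-measure at least $\delta$. This is
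impossible.

The fields in $\fh_q$ are therefore complete on $F_q$. They generate a
connected Lie group $H$ that acts locally freely and with open orbits,
and $\Delta$ acts by affine maps. If $\Delta=G$, then $F_q$ is
connected and the generators of the twisted action lie in $\fh_q$. So
$F_q$ is an ergodic affine $\Delta$-space in both cases.

Next we construct local trivializations. Work in a $\pi$-linear gauge
around $F_q$. We have $\fc\subset\fe_M$, and the local flows of $\fc$
preserve $Q$. The space $\fh_q+\fc$ projects onto the tangent space of
$M$, by fullness, and it contains the Lie algebra $\fc\cap\fd$ of $Z$.
So it is the tangent space of $Q$ along $F_q$. Let $\fr\subset\fc$ be
a complement to $\fh_q\cap\fc$. Since $F_q$ is compact, the map
$$
 (x,v)\longmapsto x\exp v
$$
is a diffeomorphism from the product of $F_q$ and a small ball in
$\fr$ onto an open subset of $Q$. By Lemma~\ref{lem-translate}, it
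carries $F_q\times\{v\}$ equivariantly onto a compact conull subset of
$F_{q\exp v}$, and so onto all of it. The differential of $\exp v$
along $S_q$ is an equivariant function with values in a space of
linear maps. By Borel density it is constant, so $\exp v$ is affine on
$F_q$. The same argument shows that $Z$ acts by affine maps.

Thus the submanifolds $F_q$ are the fibers of a fiber bundle $Q\to
B'$, whose transition maps are affine on the fibers and commute with
$\Delta$. All the fibers are isomorphic to one affine $\Delta$-space
$F$, because $Z$ permutes them and $Q/Z=M$ is connected.

The group $Z$ is algebraic, so it has finitely many components. It
acts properly on $B'$, since it acts properly on $Q$ and the fibers
are compact. Let $C$ be a maximal compact subgroup of $Z$. By Abels'
slice theorem \cite{Abels}, there is a smooth $Z$-equivariant map
$B'\to Z/C$. Let $B$ be the preimage of the base point, and let
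$\widehat M\subset Q$ be the union of the fibers over $B$. Then
$\widehat M$ is a $\Delta$-invariant principal $C$-bundle over $M$. In
particular $\widehat M$ and $B$ are compact, and (1)--(4) hold.
Finally, the Lie algebra of $C_b$ consists of constant fields tangent
to the fiber over $b$. So $K_b$ acts on that fiber as a compact
subgroup of $H$. This completes the proof of the Main Theorem.

\begin{proof}[Proof of Corollary~\ref{cor-actions}]
Affine maps preserve the normalized Haar measure of $F$. Its product
with a $C$-invariant smooth density on $B$ is thus a well defined
density on $\widehat M$, and its projection to $M$ gives (1). The
fibers of the continuous invariant map $M\to B/C$ are the submanifolds
$F/C_b$, which are finitely covered by $F/K_b$. If there is a dense
orbit, this map is constant. This proves (2).

The first assertion of (3) follows from Ratner's theorems
\cite{Ratner-measure,Ratner-top} applied to the fibers
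$\Lambda\backslash H$. The image of $\Lambda$ in the stated quotient
of $H$ is a lattice, by the theorem of Auslander and Wang (see
\cite[Chapter VIII]{Raghunathan}). By ergodicity, $G$ maps
nontrivially into the group that contains each irreducible factor of
this lattice. That group therefore has real rank at least $2$, and
Margulis' arithmeticity theorem \cite{Zimmer-book} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-foliations}]
We use the construction of \cite{Zimmer-Lie,Quiroga-Lie}. Let $M'$ be
a component of the space of isometric coverings of $G/K$ onto leaves.
It is a compact manifold on which $G$ acts locally freely by
precomposition. The quotient $M'/K$ is a finite covering of $M$, and
its leaves are the images of the $G$-orbits.

Since the foliation is totally geodesic, sliding along curves
perpendicular to the leaves defines local isometries between leaves.
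These act on coverings by postcomposition. As in
\cite[Section~3]{Quiroga-Lie}, they define a $G$-invariant complement
$\mathcal H$ to the orbits in $M'$. This complement is isomorphic to
the pull-back of the normal bundle of the foliation, so the transverse
connection gives it a $G$-invariant connection. The tangent bundle to
the orbits has the $G$-invariant connection for which the generators
of the action are parallel. Their direct sum is a $G$-invariant affine
connection on $M'$. The transverse measure and the Haar measure of $G$
define a finite invariant measure on $M'$ that is not singular. The
Main Theorem now gives $M'=\widehat M/C$.

If the foliation has a dense leaf, then finitely many $G$-orbits have
dense union in $M'$. The connected space $B/C$ is then finite, and so
it is a point. Hence $M'$ is finitely covered by $\Lambda\backslash
H/K_b$, and the last claim follows by taking the quotient by $K$.
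\end{proof}

\end{document}
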